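\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\fst}{\mathsf{fst}}
\newcommand{\snd}{\mathsf{snd}}
\newcommand{\eq}{\mathsf{eq}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Nand}{\mathsf{Nand}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathbb{N}}

\title{Binary Logical Relations Characterize $\lambda$-Definability}
\author{Claude}
\date{Autonomous unpublished manuscript}

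\begin{document}
\maketitle

\begin{abstract}
We show that an element of the full type hierarchy over an infinite set is
$\lambda$-definable if and only if it is invariant under all binary logical
relations. This answers a question raised in 1973 by Plotkin, who proved the
statement up to order two and used Kripke relations above it. The proof turns the
arguments of a functional into \emph{open} objects, so that finding its head
variable becomes a \emph{first-order} problem. We also show that three fixed
relations suffice for all types at once, and that in the parametric PER model of
System F every element of a closed type with positive quantifiers is definable.
\end{abstract}

\section{Introduction}

Models of higher-order languages usually contain many elements that no program
denotes. The standard way of recognizing such elements is to exhibit a symmetry
which all programs respect and which the element breaks. Invariance under
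permutations of the ground set is one such symmetry~\cite{Lauchli}. A stronger
one is invariance under \emph{logical relations}~\cite{Plotkin73}, which are
obtained from a relation on the ground set by asking that related functions send
related arguments to related results. The same principle underlies Reynolds'
account of parametric polymorphism~\cite{Reynolds}.

In the memorandum which introduced logical relations, Plotkin asked whether this
method is complete: is every invariant element definable? For the full type
hierarchy over an infinite set, he showed that binary relations characterize
definability at types of order at most two. To cover all types he changed the
notion of relation, indexing it by possible
worlds~\cite{Plotkin73,Plotkin80}.

Later characterizations at all types also enrich either the relations or the
model. Statman adjoins infinitely many indeterminates to the
model~\cite{Statman}. Jung and Tiuryn use Kripke relations of varying
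arity~\cite{JT}, which were then adapted to PCF~\cite{OR} and to sum
types~\cite{FS}. Atkey uses Kripke relations to prove that the polymorphic
encoding of binders, which has order three, is adequate~\cite{Atkey}. The
completeness results for ordinary relations in~\cite{Sieber,GMM}, instead, stop at
order two. Over \emph{finite} ground sets the answer to Plotkin's question is
negative in general, as a consequence of Loader's undecidability
theorem~\cite{Loader}. Over infinite ground sets it has, to our knowledge,
remained open from order three onwards.

Here we answer it positively. The idea we start from is the one behind the open
higher-order logic of Dal Lago, Gavazzo and Ghyselen~\cite{OHOL}, and behind the
open logical relations of Barthe et al.~\cite{OLR} on which that logic is based.
Higher-order objects are made to depend on a context $\Theta$ of global ground
parameters. An object of ground type then becomes a first-order function of
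$\Theta$, and one can ask for first-order properties of it. In those works the
property is, for instance, continuity. For us $\Theta$ is infinite, with one
parameter for each call that a functional could make to its arguments, and the
property is \emph{being a projection}.

We make three contributions.
\begin{itemize}
\item We prove that, over any infinite set and at any simple type, invariance
  under binary logical relations coincides with $\lambda$-definability
  (Theorem~\ref{t:main}).
\item We show that three binary relations, or a single relation of arity six,
  already characterize definability at all types (Theorem~\ref{t:three}).
\item We carry the argument over to the parametric PER model of System F, and
  obtain definability at all closed types whose quantifiers occur positively
  (Theorem~\ref{t:per}). These include the ML types.
\end{itemize}

\section{Finding the Head Call, Relationally}\label{s:informal}

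Let us look at the difficulty on the simplest type of order three. Let $D$ be an
infinite set, and let $\Phi$ be an invariant functional of type
$((o\to o)\to o)\to o$ over $D$. Every closed normal term of this type has the
form $\lambda F.\,F\,t$. To define $\Phi$ we should thus find, for each
$F:D^D\to D$, the function $g$ to which $\Phi$ applies $F$ in its outermost call.
The value $\Phi(F)$ does not reveal $g$, since $F$ is far from injective.

A natural attempt, familiar from Kleene's predecessor, is to instrument $F$ so
that it returns its argument along with its result. Up to order two this can be
done, because the arguments to be recorded are ground and there is a bijection
$\pair{-,-}:D\times D\to D$. At order three it cannot: an element of $D^D$ does
not fit into an element of $D$.

So we do not record $g$. We introduce a ground parameter for every $g\in D^D$,
plus a spare parameter $*$, and we let $F$ return the \emph{value of the
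parameter} named by its argument. For a valuation $\theta$ of the parameters, put
\[
F^\theta(h)=\pair{F(g),\theta(g)},
\qquad\text{where } g(d)=\fst\bigl(h\pair{d,\theta(*)}\bigr).
\]
A single valuation tells us little about $g$. But $\theta\mapsto F^\theta$ is an
open object, and
\[
L(\theta)=\snd\bigl(\Phi(F^\theta)\bigr)
\]
is a first-order function of the parameters. If $\Phi$ is the denotation of
$\lambda F.\,F(\lambda x.\,F(\lambda y.\,x))$, for example, then
$L(\theta)=\theta(g_0)$ with $g_0(d)=F(\lambda y.\,d)$. The outermost call is the
one parameter on which $L$ depends.

For an arbitrary invariant $\Phi$, we shall see that $L$ inherits from $\Phi$ the
preservation of binary relations. This forces $L$ to be the limit along an
ultrafilter, and the ultrafilter is principal by a theorem of Ulam. Hence $L$ is a
projection, and $\Phi$ has an outermost call. It then remains to show that this
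call depends on $F$ in an invariant way, and that the process of extracting calls
comes to an end.

\section{Preliminaries}\label{s:prelim}

We work in ZFC. Simple types are given by $\sigma,\tau::=o\mid\sigma\to\tau$.
Every type is uniquely of the form $\sigma_1\to\cdots\to\sigma_m\to o$. Its order
is $0$ if $m=0$, and one more than the largest order of the $\sigma_j$ otherwise.
The \emph{full type hierarchy} over a set $D$ consists of $D_o=D$ and of the sets
$D_{\sigma\to\tau}$ of all functions from $D_\sigma$ to $D_\tau$. An element of
$D_\sigma$ is \emph{definable} if it is the denotation of a closed simply typed
$\lambda$-term without constants.

\subsection{Logical Relations}

\begin{definition}
A relation $R\subseteq D^n$ is lifted to relations $R_\sigma\subseteq D_\sigma^n$
by $R_o=R$ and
\[
(f_1,\dots,f_n)\in R_{\sigma\to\tau}\iff
(f_1g_1,\dots,f_ng_n)\in R_\tau\text{ for all }(g_1,\dots,g_n)\in R_\sigma .
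\]
An element $\Phi\in D_\sigma$ is \emph{invariant} under $R$ if
$(\Phi,\dots,\Phi)\in R_\sigma$.
\end{definition}

By the fundamental lemma of logical relations~\cite{Plotkin73}, definable elements
are invariant under every $R$. Relations are binary unless otherwise stated. We
often omit type subscripts, we relate tuples componentwise, and we identify a
function $p:D\to D$ with its graph $\{(d,p(d))\mid d\in D\}$. An immediate
induction shows that the identity relation $\id$ lifts to the identity, and the
full relation $D\times D$ to the full relation, at every type.

\subsection{Transport along Ground Maps}

We shall have to move functionals from one relation to another. Write
$(u,u'):R\to S$ when $d\mathrel{R}d'$ implies $u(d)\mathrel{S}u'(d')$. Given
$u,v:D\to D$, define $[u,v]_\sigma:D_\sigma\to D_\sigma$ by
\[
[u,v]_o=u,\qquad
[u,v]_{\sigma\to\tau}(f)=[u,v]_\tau\circ f\circ[v,u]_\sigma .
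\]

\begin{lemma}\label{l:transport}
The following hold at every type $\sigma$.
\begin{enumerate}
\item $[\id,\id]$ is the identity, and $[u,v]\circ[u',v']=[u\circ u',\,v'\circ v]$.
\item If $(u,u'):R\to S$ and $(v,v'):S\to R$, then
  $([u,v],[u',v']):R_\sigma\to S_\sigma$.
\item If $p\circ i=\id$, and $f$ is related to $f'$ by the lifting of the graph
  of $p$, then $[p,i](f)=f'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 is a direct induction on $\sigma$. Item 2 is also proved by induction, the
base case being the hypothesis. Let $f\mathrel{R_{\sigma\to\tau}}f'$ and
$g\mathrel{S_\sigma}g'$. The induction hypothesis at $\sigma$, with $R$ and $S$
exchanged, gives $[v,u]g\mathrel{R_\sigma}[v',u']g'$. We apply $f$ and $f'$, and
then the induction hypothesis at $\tau$. For item 3, apply item 2 to
$(p,\id):p\to\id$ and $(i,\id):\id\to p$.
\end{proof}

\section{From Invariance to Definability}\label{s:main}

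Throughout this section $D$ is an infinite set. We fix distinct elements
$0,1,2\in D$ and a bijection $\pair{-,-}:D\times D\to D$, with projections
$\fst,\snd:D\to D$. The function $\eq:D\to D$ sends $\pair{d,e}$ to $1$ if $d=e$,
and to $0$ otherwise. We also fix a relation $G\subseteq D\times D$ which is
\emph{rigid}, meaning that the identity is the only $u:D\to D$ with
$(u,u):G\to G$. Every set carries a rigid relation, by a theorem of Vop\v{e}nka,
Pultr and Hedrl\'in~\cite{VPH}. Finally, we put
\begin{gather*}
\QQ=\{G,\fst,\snd,\eq\},\qquad
\Delta=\{\pair{d,d}\mid d\in D\},\qquad
\Nand=\{(0,0),(0,1),(1,0)\},\\
R\otimes Q=\{(\pair{d,e},\pair{d',e'})\mid d\mathrel{R}d'\text{ and }e\mathrel{Q}e'\}.
\end{gather*}

\begin{definition}
Let $\RR$ be the least set of binary relations on $D$ which contains $D\times D$,
$\Delta\times\Delta$, $\fst$, and $\id\otimes Q$ for each $Q\in\QQ$, and which is
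closed under $R\mapsto R\otimes\Nand$. An element is \emph{$\RR$-invariant} if it
is invariant under every relation in $\RR$.
\end{definition}

The set $\RR$ is countable and its members are nonempty. Our goal is to show that
$\RR$-invariant elements are definable. The relation $G$ serves only to keep $\RR$
countable, which matters in Section~\ref{s:three}. Until then, it could be
replaced by the family of all singletons $\{(d,d)\}$.

\subsection{Opening the Arguments}

Fix a type $\sigma=\sigma_1\to\cdots\to\sigma_m\to o$, where
$\sigma_j=\tau_{j,1}\to\cdots\to\tau_{j,k_j}\to o$. The letters $a,a'$ range over
\emph{argument tuples}, that is, over $D_{\sigma_1}\times\cdots\times D_{\sigma_m}$.
For $\Phi\in D_\sigma$ we write $\Phi\,a$ for $\Phi\,a_1\cdots a_m$.

\begin{definition}
A \emph{call} is a tuple $z=(j,g_1,\dots,g_{k_j})$ with $1\le j\le m$ and
$g_l\in D_{\tau_{j,l}}$. We say that $j$ is its \emph{index}, and we put
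$a(z)=a_j\,g_1\cdots g_{k_j}$. Two calls are \emph{$R$-related} if they have the
same index and their remaining components are $R$-related.
\end{definition}

The context $\Theta$ has one ground parameter for each call, and one more.
Formally, $\Theta$ is the set of all calls together with a new element $*$. A
\emph{valuation} is a function $\theta\in D^\Theta$.

\begin{definition}
Let $\theta$ be a valuation, and let $i_\theta(d)=\pair{d,\theta(*)}$. For an
argument tuple $a$, the argument tuple $a^\theta$ is defined by
\[
a^\theta_j\,g_1\cdots g_{k_j}=\pair{a(z),\theta(z)},\qquad\text{where }
z=\bigl(j,\;[\fst,i_\theta]g_1,\;\dots,\;[\fst,i_\theta]g_{k_j}\bigr).
\]
\end{definition}

One should read $\pair{d,e}$ as the value $d$ carrying the tag $e$. Then
$a_j^\theta$ erases the tags from its arguments, behaves as $a_j$, and tags the
result with the parameter which names the call. The next lemma says that tags do
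not affect values, and that tagging respects relations.

\begin{lemma}\label{l:open}
\leavevmode
\begin{enumerate}
\item The tuple $a^\theta$ is related to $a$ by the lifting of $\fst$.
\item Let $R$ and $Q$ be relations on $D$. Suppose that $a\mathrel{R}a'$, that
  $\theta(*)\mathrel{Q}\theta'(*)$, and that $\theta(z)\mathrel{Q}\theta'(z')$
  whenever $z$ and $z'$ are $R$-related calls. Then $a^\theta$ is
  $(R\otimes Q)$-related to $a'^{\,\theta'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, let $\vec g$ be related to $\vec g\,'$ by the lifting of $\fst$. By
Lemma~\ref{l:transport}(3) we have $[\fst,i_\theta]g_l=g'_l$ for every $l$. Hence
$\fst(a_j^\theta\,\vec g)=a_j\,\vec g\,'$, as required.

For item 2, notice that $(\fst,\fst):R\otimes Q\to R$. Moreover
$(i_\theta,i_{\theta'}):R\to R\otimes Q$, because $\theta(*)\mathrel{Q}\theta'(*)$.
Let $\vec g$ and $\vec g\,'$ be $(R\otimes Q)$-related, and let $z$ and $z'$ be the
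calls occurring in the definitions of $a_j^\theta\,\vec g$ and
$a_j'^{\,\theta'}\vec g\,'$. By Lemma~\ref{l:transport}(2), $z$ and $z'$ are
$R$-related. Therefore $a(z)\mathrel{R}a'(z')$ and
$\theta(z)\mathrel{Q}\theta'(z')$.
\end{proof}

\subsection{A First-Order Property}

We now set higher types aside and consider functions $L:D^\Theta\to D$. Such a
function \emph{preserves} $Q$ if $L(\theta)\mathrel{Q}L(\theta')$ whenever
$\theta(z)\mathrel{Q}\theta'(z)$ for all $z\in\Theta$. The only thing we need to
know about $\Theta$ is that, for some finite $n$, it injects into the $n$-fold
power set of $D$. This holds because it holds for each $D_\tau$.

The ingredients of the next proposition are classical. The link between such
functions and ultrafilters goes back to Isbell~\cite{Isbell} and to Galvin and
Horn~\cite{GH}, and the last step is Ulam's~\cite{Ulam}. We give the whole
argument.

\begin{proposition}\label{p:proj}
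If $L:D^\Theta\to D$ preserves the relations in $\QQ$, then there is a unique
$z\in\Theta$ such that $L(\theta)=\theta(z)$ for every $\theta$.
\end{proposition}

\begin{proof}
Uniqueness is clear. Write $\hat d$ for the constant valuation with value $d$. The
map $d\mapsto L(\hat d)$ preserves $G$, so $L(\hat d)=d$. Since $L$ preserves
$\fst$, $\snd$ and $\eq$, it commutes with these functions applied pointwise. In
particular $L\pair{\theta,\theta'}=\pair{L\theta,L\theta'}$, where valuations are
paired pointwise.

For $A\subseteq\Theta$ let $\chi_A:\Theta\to\{0,1\}$ be its characteristic
function, and let $\UU=\{A\mid L(\chi_A)=1\}$. Then $\Theta\in\UU$ and
$\emptyset\notin\UU$. The characteristic function of $\theta^{-1}(d)$ is
$\eq\circ\pair{\theta,\hat d}$, which $L$ sends to $\eq\pair{L\theta,d}$. Thus
\begin{equation}\label{e:fibre}
L(\theta)=d\iff\theta^{-1}(d)\in\UU .
\end{equation}

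We first check that $\UU$ is an ultrafilter. If $\Theta$ is split into three
possibly empty parts, then exactly one part is in $\UU$. Indeed, let $\theta$ take
the values $0,1,2$ on the parts. By~\eqref{e:fibre} exactly one fibre of $\theta$
is in $\UU$, and this fibre is one of the parts because it is nonempty. Write $A^c$
for the complement of $A$.
\begin{itemize}
\item The splitting $(A,A^c,\emptyset)$ shows that exactly one of $A$ and $A^c$ is
  in $\UU$.
\item If $A\in\UU$ and $A\subseteq B$, the splitting $(A,B\setminus A,B^c)$ gives
  $B^c\notin\UU$, so $B\in\UU$.
\item If $A,B\in\UU$, then neither $A^c$ nor $A\setminus B\subseteq B^c$ is in
  $\UU$. The splitting $(A\cap B,A\setminus B,A^c)$ then gives $A\cap B\in\UU$.
\end{itemize}

Next we show that $\UU$ is principal. Say that $\UU$ \emph{settles} a set $E$ if
every function $\Theta\to E$ has a fibre in $\UU$. In that case $\UU$ also settles
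every set which injects into $E$. By~\eqref{e:fibre}, $\UU$ settles $D$.

Suppose that $\UU$ settles an infinite set $E$, and let $A_e\in\UU$ for each
$e\in E$. Send the elements of $\bigcap_eA_e$ to a new point $\infty$, and any
other $z$ to some $e$ with $z\notin A_e$. The fibre over $e$ is disjoint from
$A_e$, so it is not in $\UU$. As $E\cup\{\infty\}$ injects into $E$, we get
$\bigcap_eA_e\in\UU$. It follows that $\UU$ settles $\{0,1\}^E$. Indeed, each
coordinate of a function $\Theta\to\{0,1\}^E$ is constant on some $A_e\in\UU$, and
the function is then constant on $\bigcap_eA_e$.

By induction, $\UU$ settles every finitely iterated power set of $D$, and so it
settles $\Theta$. Some fibre $\{z\}$ of the identity of $\Theta$ is therefore in
$\UU$. By~\eqref{e:fibre}, $L(\theta)=\theta(z)$ for all $\theta$.
\end{proof}

\subsection{Head Calls}

Let us go back to an $\RR$-invariant $\Phi\in D_\sigma$. Applying it to open
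arguments gives an open object of ground type, to which Proposition~\ref{p:proj}
applies.

\begin{proposition}\label{p:head}
For every argument tuple $a$ there is a unique call $z_a$, the \emph{head call} of
$\Phi$ at $a$, such that
\begin{equation}\label{e:head}
\Phi\,a^\theta=\pair{\Phi\,a,\;\theta(z_a)}\qquad\text{for every valuation }\theta .
\end{equation}
Moreover, $\Phi\,a=a(z_a)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:open}(1) and invariance under $\fst$, we have
$\fst(\Phi\,a^\theta)=\Phi\,a$. Put $L(\theta)=\snd(\Phi\,a^\theta)$, and let
$Q\in\QQ$. Suppose that $\theta(z)\mathrel{Q}\theta'(z)$ for all $z\in\Theta$.
Since $\id$-related calls are equal, Lemma~\ref{l:open}(2) shows that $a^\theta$
and $a^{\theta'}$ are $(\id\otimes Q)$-related. Invariance under $\id\otimes Q$
gives $L(\theta)\mathrel{Q}L(\theta')$. So $L$ preserves the relations in $\QQ$,
and Proposition~\ref{p:proj} yields a unique $z_a\in\Theta$
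satisfying~\eqref{e:head}.

Now choose the valuation with $\theta(z)=a(z)$ for every call $z$, and with
$\theta(*)$ different from $\Phi\,a$. All fully applied values of each $a_j^\theta$
lie in $\Delta$, so $a^\theta$ is $(\Delta\times\Delta)$-related to itself. By
invariance, $\Phi\,a^\theta\in\Delta$. In view of~\eqref{e:head}, this means that
$\Phi\,a=\theta(z_a)$. Hence $z_a\neq *$, and $\Phi\,a=a(z_a)$.
\end{proof}

In particular calls exist, so no element of type $o$ is $\RR$-invariant. We have
not yet compared the head calls at different tuples. This is the purpose of the
relation $\Nand$.

\begin{proposition}\label{p:rel}
If $R\in\RR$ and $a\mathrel{R}a'$, then $z_a$ and $z_{a'}$ are $R$-related.
\end{proposition}

\begin{proof}
Suppose that they are not, and let $\theta$ and $\theta'$ be the characteristic
functions of $\{z_a\}$ and $\{z_{a'}\}$. Then $\theta(*)=\theta'(*)=0$. Moreover,
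$(\theta(z),\theta'(z'))\neq(1,1)$ whenever $z$ and $z'$ are $R$-related. By
Lemma~\ref{l:open}(2), $a^\theta$ and $a'^{\,\theta'}$ are
$(R\otimes\Nand)$-related. Since $R\otimes\Nand\in\RR$, so are $\Phi\,a^\theta$ and
$\Phi\,a'^{\,\theta'}$. But by~\eqref{e:head} both have second component $1$, and
$(1,1)\notin\Nand$.
\end{proof}

\begin{corollary}[Decomposition]\label{c:dec}
If $\Phi\in D_\sigma$ is $\RR$-invariant, there are an index $j$ and
$\RR$-invariant elements $\Phi_l$ of type
$\sigma_1\to\cdots\to\sigma_m\to\tau_{j,l}$, for $1\le l\le k_j$, such that
\[
\Phi\,a=a_j\,(\Phi_1\,a)\cdots(\Phi_{k_j}\,a)\qquad\text{for every }a .
\]
\end{corollary}

\begin{proof}
Any two argument tuples are $(D\times D)$-related. By Proposition~\ref{p:rel}, all
head calls thus have the same index $j$. Define the $\Phi_l$ by
$z_a=(j,\Phi_1\,a,\dots,\Phi_{k_j}\,a)$. They are $\RR$-invariant by
Proposition~\ref{p:rel}, and the equation is the last claim of
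Proposition~\ref{p:head}.
\end{proof}

\subsection{Reading Back a Term}

Corollary~\ref{c:dec} plays the role that decomposition lemmas play in game
semantics~\cite{Abramsky}. Iterating it produces a B\"ohm tree, which we have to
show is finite. The types of the $\Phi_l$ may be larger than that of $\Phi$, so we
cannot argue by induction on types. We use instead a numerical interpretation, in
the spirit of Gandy~\cite{Gandy}.

\begin{theorem}\label{t:main}
Let $D$ be an infinite set, $\sigma$ a simple type, and $\Phi\in D_\sigma$. The
following are equivalent:
\begin{enumerate}
\item $\Phi$ is definable;
\item $\Phi$ is invariant under every binary relation on $D$;
\item $\Phi$ is $\RR$-invariant.
\end{enumerate}
\end{theorem}

\begin{proof}
Only the implication from 3 to 1 needs a proof. Fix functions $\iota:\NN\to D$ and
$\nu:D\to\NN$ with $\nu\circ\iota=\id$. By induction on
$\sigma=\sigma_1\to\cdots\to\sigma_m\to o$, define a \emph{weight}
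$w_\sigma:D_\sigma\to\NN$ and an element $s_\sigma\in D_\sigma$:
\[
w_\sigma(f)=\nu(f\,s_{\sigma_1}\cdots s_{\sigma_m}),\qquad
s_\sigma\,g_1\cdots g_m=\iota\Bigl(1+\sum_{l=1}^m w_{\sigma_l}(g_l)\Bigr).
\]
We show that $\RR$-invariant elements are definable by induction on their weight,
for all types simultaneously. Decompose $\Phi$ as in Corollary~\ref{c:dec}, and
evaluate it at $s=(s_{\sigma_1},\dots,s_{\sigma_m})$. We obtain
\[
w(\Phi)=\nu\bigl(s_{\sigma_j}(\Phi_1\,s)\cdots(\Phi_{k_j}\,s)\bigr)
=1+\sum_l w(\Phi_l\,s)=1+\sum_l w(\Phi_l).
\]
The last equality holds because $w(\Phi_l)$ is computed by applying $\Phi_l$ first
to $s$, and then to the elements $s_\tau$ for the argument types $\tau$ of
$\tau_{j,l}$. Each $\Phi_l$ is thus $\RR$-invariant and of smaller weight, so it is
the denotation of a closed term $t_l$. Then $\Phi$ is the denotation of
$\lambda\vec x.\;x_j\,(t_1\,\vec x)\cdots(t_{k_j}\,\vec x)$.
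\end{proof}

As a consequence, an element which respects all binary relations also respects all
Kripke relations and all open logical relations, since definable elements do.

\begin{remark}
Unary relations would not be enough, even together with permutations. The function
sending $x,y,z$ to $z$ if $x=y$, and to $x$ otherwise, is invariant under both, and
it is not a projection. Nor can we drop the assumption that $D$ is infinite: over a
finite set invariance under binary relations is decidable, whereas there is a
finite set over which definability is not~\cite{Loader}.
\end{remark}

\begin{example}[Constants]
The theorem concerns the pure calculus. Take $D=\mathbb{R}$, and add a constant for
every continuous function $\mathbb{R}^n\to\mathbb{R}$. If these constants are
invariant under a relation $R$ of finite arity, then so is \emph{every}
$f:\mathbb{R}\to\mathbb{R}$, because $f$ agrees with a polynomial on the entries of
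any given tuple of $R$. Yet only continuous $f$ are definable, as an open logical
relation shows~\cite{OLR}. In the setting of~\cite{OHOL}, open relations are
therefore strictly stronger than ordinary ones.
\end{example}

\subsection{Three Relations Are Enough}\label{s:three}

Since $\RR$ is countable, its members can be placed side by side in one relation on
sequences. Two more relations then give access to each coordinate.

\begin{theorem}\label{t:three}
On every infinite set $D$ there are three binary relations such that an element of
any type is definable if and only if it is invariant under all three. There is also
a single relation of arity six whose invariant elements are exactly the definable
ones.
\end{theorem}

\begin{proof}
Enumerate $\RR$ as $(R_n)_{n\in\mathbb{Z}}$, and choose sequences
$u,v\in D^{\mathbb{Z}}$ with $u_n\mathrel{R_n}v_n$ for all $n$. Let $W$ be the set
of sequences which differ in finitely many places from a shift of $u$ or from a
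shift of $v$. It has the cardinality of $D$, and we identify $D$ with $W$ through a
bijection. This gives coordinate maps $\pi_n:D\to D$, and a shift permutation $S$
of $D$ with $\pi_n=\pi_0\circ S^n$. The three relations are $S$, $\pi_0$, and
\[
T=\{(d,d')\mid \pi_n(d)\mathrel{R_n}\pi_n(d')\text{ for all }n\}.
\]

Let $\Phi$ be invariant under them, and fix $n$. By Lemma~\ref{l:transport}(3) we
have $[S,S^{-1}]\Phi=\Phi$, and hence $[S^n,S^{-n}]\Phi=\Phi$ by
Lemma~\ref{l:transport}(1). If $i$ is any section of $\pi_n$, then $S^n\circ i$ is
a section of $\pi_0$. The same two items give
\begin{equation}\label{e:coord}
[\pi_n,i]\,\Phi=[\pi_0,S^n\circ i]\bigl([S^n,S^{-n}]\Phi\bigr)
=[\pi_0,S^n\circ i]\,\Phi=\Phi .
\end{equation}
Let $i(d)$ and $i'(d)$ be the sequences $u$ and $v$ with their $n$-th entry
replaced by $d$. Both $i$ and $i'$ are sections of $\pi_n$. We have
$(i,i'):R_n\to T$ and $(\pi_n,\pi_n):T\to R_n$. Since $\Phi$ is invariant under
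$T$, Lemma~\ref{l:transport}(2) shows that $[\pi_n,i]\Phi$ is $R_n$-related to
$[\pi_n,i']\Phi$. By~\eqref{e:coord}, $\Phi$ is invariant under $R_n$. As $n$ was
arbitrary, $\Phi$ is definable by Theorem~\ref{t:main}. The converse is the
fundamental lemma.

For the last claim, take the cartesian product $S\times\pi_0\times T\subseteq D^6$
of the three relations. The lifting of a nonempty relation is nonempty at every
type, as it contains a pair of constant functions. It follows by induction on types
that the lifting of the product is the product of the liftings. Invariance under
the product is thus invariance under each factor.
\end{proof}

\section{Parametric Polymorphism}\label{s:per}

Plotkin's question has a counterpart for models of System F, where it is known as
\emph{full completeness}: is every element of a given closed type definable? This
holds for algebraic types in the PER model~\cite{HRR}, and for ML types in a PER
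model built for the purpose over partial involutions~\cite{AL}. For types with
positive quantifiers there is a completeness theorem in which the realizers are
$\lambda$-terms~\cite{FN}. We now treat all types with positive quantifiers in the
parametric PER model of Bainbridge, Freyd, Scedrov and Scott~\cite{BFSS}, which is
defined from Kleene application and ordinary binary relations.

Let us recall that model. We identify a partial equivalence relation (PER) on $\NN$
with its set of classes, and call the members of a class its \emph{codes}. A
relation between two PERs is any relation between their sets of classes. A type
$\tau$ is interpreted as a PER $\sem{\tau}\rho$ for each assignment $\rho$ of PERs
to type variables. It is also interpreted as a relation $\sem{\tau}R$ for each
family $R$ of relations $R_X\subseteq\rho(X)\times\rho'(X)$.
\begin{itemize}
\item An element of $\sem{\sigma\to\tau}\rho$ is a function tracked on codes by a
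  partial recursive function. Relations are lifted as in Section~\ref{s:prelim}.
\item Two families $(f_A)_A$ and $(f'_B)_B$, indexed by PERs, are related by
  $\sem{\forall X.\tau}R$ when $f_A$ and $f'_B$ are related by
  $\sem{\tau}(R[X\mapsto Q])$ for all $A$, $B$ and $Q\subseteq A\times B$. An
  element of $\sem{\forall X.\tau}\rho$ is a family
  $f_A\in\sem{\tau}(\rho[X\mapsto A])$ which has a common code, and which is
  related to itself when $R$ consists of identities.
\end{itemize}
We use the basic properties of this model~\cite{BFSS}. It validates
$\beta\eta$-equality. Identity relations are lifted to identity relations
(\emph{identity extension}). Every term sends related environments to related
values (\emph{abstraction}), and is tracked by a code which does not depend on
$\rho$.

\begin{definition}
\emph{Positive} and \emph{negative} types are given by the grammar
\[
P::=\forall\vec X.\,N_1\to\cdots\to N_m\to X,\qquad
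N::=P_1\to\cdots\to P_k\to X .
\]
\end{definition}

Any type whose quantifiers all occur positively is definably isomorphic to a
positive type, by moving quantifiers across arrows. This covers the ML types
$\forall\vec X.\tau$, where $\tau$ is quantifier-free.

Transport extends to this setting. Given tracked maps $u_X$ and $v_X$ in opposite
directions for each free variable $X$ of $\tau$, define $[u,v]_\tau$ as before, with
$[u,v]_X=u_X$, with the identity at bound variables, and with
$[u,v]_{\forall Y.\tau}f=\Lambda Y.\,[u,v]_\tau(f\,Y)$. This is the denotation of a
term with free variables $u_X$ and $v_X$. Lemma~\ref{l:transport}(2) then holds by
abstraction, and Lemma~\ref{l:transport}(3) follows from it by identity extension.
The proof below is shorter than that of Theorem~\ref{t:main}, because the context
$\Theta$ is now itself an object of the model. We can take the identity of $\Theta$
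as the valuation, and no ultrafilter is needed.

\begin{theorem}\label{t:per}
In the parametric PER model, every element of a closed positive type is the
denotation of a closed term of System F.
\end{theorem}

\begin{proof}
Let $\Phi$ be an element of $\forall\vec X.\,N_1\to\cdots\to N_m\to Y_0$, where
$N_j=P_{j,1}\to\cdots\to P_{j,k_j}\to Y_j$ and all the $Y_j$ are among $\vec X$.

\emph{Opening the arguments.} Given $\rho$, let $\Theta_\rho$ be the PER whose
elements are $*$ and the calls $(j,\vec g)$ with $g_l\in\sem{P_{j,l}}\rho$, coded as
tagged tuples. Let $\hat\rho(X)=\rho(X)\times\Theta_\rho$, with first projection
$\fst$, and let $i(d)=(d,*)$. For an argument tuple $a$ over $\rho$, define an
argument tuple $\hat a$ over $\hat\rho$ by
\[
\hat a_j\,\vec g=(a(z),z),\qquad\text{where }z=(j,[\fst,i]\,\vec g).
\]
Let $z_a$ be the second component of $\Phi_{\hat\rho}\,\hat a$. Codes for $\hat a$,
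and hence for $z_a$, are computed from codes for $a$ by an algorithm which does not
depend on $\rho$. We now apply the parametricity of $\Phi$ to three families of
relations.
\begin{enumerate}
\item As in Lemma~\ref{l:open}(1), $\hat a$ is related to $a$ by the graphs of
  $\fst$. So $\Phi_{\hat\rho}\,\hat a=(\Phi_\rho\,a,z_a)$.
\item Let $C_X$ consist of the pairs $(a(z),z)$, where $z$ is a call whose index
  $j$ satisfies $Y_j=X$. All fully applied values of $\hat a_j$ lie in $C_{Y_j}$,
  so $\hat a$ is related to itself by the relations $C_X\times C_X$. Hence $z_a$ is
  a call, its index $j$ satisfies $Y_j=Y_0$, and $\Phi_\rho\,a=a(z_a)$.
\item Let $R$ relate $\rho$ to $\rho'$, and let $a\mathrel{R}a'$. Let
  $Q\subseteq\Theta_\rho\times\Theta_{\rho'}$ consist of $(*,*)$ and of the pairs
  of $R$-related calls. As in Lemma~\ref{l:open}(2), $\hat a$ and $\hat a'$ are
  related by the componentwise relations $R_X\otimes Q$. Hence $z_a$ and $z_{a'}$
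  are $R$-related.
\end{enumerate}

\emph{Decomposition.} In item 3, let $\rho'$ assign a one-element PER to every
variable, let $a'$ consist of constant functions, and let each $R_X$ be the full
relation. Then $a\mathrel{R}a'$ for every $\rho$ and $a$, so all the calls $z_a$
have the same index $j$. Define $\Phi_l$ by
$z_a=(j,(\Phi_1)_\rho\,a,\dots,(\Phi_{k_j})_\rho\,a)$. Each family $\Phi_l$ has a
common code, and it respects all relations by item 3. It is thus an element of
\[
\forall\vec X.\,N_1\to\cdots\to N_m\to P_{j,l}.
\]
We regard this type as closed and positive, by moving the leading quantifiers of
$P_{j,l}$ to the front. If each $\Phi_l$ is the denotation of a term $t_l$, then by
item 2 the term
\[
\Lambda\vec X.\,\lambda\vec x.\;x_j\,(t_1\,\vec X\,\vec x)\cdots(t_{k_j}\,\vec X\,\vec x)
\]
has the type of $\Phi$ and denotes $\Phi$.

\emph{Termination.} Interpret every type variable as the PER $\NN$. For positive
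$P$ and negative $N$ as in the grammar, define by induction
\[
w_P(f)=f_{\NN,\dots,\NN}\;s_{N_1}\cdots s_{N_m},\qquad
s_N\,g_1\cdots g_k=1+\sum_l w_{P_l}(g_l).
\]
The same induction shows that these functions are tracked, so each $s_N$ is an
element of the model. As in the proof of Theorem~\ref{t:main}, we get
$w(\Phi)=1+\sum_l w(\Phi_l)$, and we conclude by induction on $w(\Phi)$.
\end{proof}

The restriction on quantifiers cannot be removed. If $\mathsf{Nat}$ is the type of
Church numerals, then $\mathsf{Nat}\to\mathsf{Nat}$ has one negative quantifier. In
the model it contains all total recursive functions, and not all of these are
definable.

\subsection{An Application to Binders}

Higher-order abstract syntax represents closed untyped $\lambda$-terms in the type
\[
\mathsf{Tm}=\forall X.\,((X\to X)\to X)\to(X\to X\to X)\to X ,
\]
whose two arguments stand for abstraction and application. The closed long normal
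forms of $\mathsf{Tm}$ are exactly the encodings of closed untyped terms. A model
might nevertheless contain exotic elements, which encode no term.
Atkey~\cite{Atkey} rules them out in a model whose quantifiers are constrained by
Kripke relations. Since $\mathsf{Tm}$ is positive, Reynolds' original condition is
already enough.

\begin{corollary}
In the parametric PER model, every element of $\mathsf{Tm}$ is the encoding of a
closed untyped $\lambda$-term.
\end{corollary}

\section{Conclusion}

We have shown that ordinary binary logical relations characterize
$\lambda$-definability at all types over any infinite set, that three of them
suffice, and that the same method gives full completeness of the parametric PER
model at positive types. The common step is to let the arguments of a functional
depend on one ground parameter per call, and to read the head call off the
resulting first-order function.

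Two questions are left open by our proofs. We do not know the least arity of a
single relation which characterizes definability, and six is unlikely to be
optimal. Moreover, Proposition~\ref{p:proj} relies on the axiom of choice, and we do
not know whether Theorem~\ref{t:main} can be proved without it for $D=\NN$.

\end{document}
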